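\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\ba}{\mathbf a}
\newcommand{\id}{\mathrm{id}}
\newcommand{\irr}{\Sigma^{\mathrm{irr}}}
\newcommand{\red}{\Sigma^{\mathrm{red}}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\hol}{hol}

\title{Instantons, small energy, and stable isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
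For every $k$, we construct a diffeomorphism of a compact simply connected $4$-manifold, bounded by an integer homology sphere, which is topologically isotopic to the identity but is not smoothly isotopic to it after $k$ stabilizations by $S^2\times S^2$. Examples were previously known for $k\leq 2$. The diffeomorphism remains non-trivial after connected sum with any closed simply connected $4$-manifold with $b^+\leq k$. As an application, we obtain topologically isotopic systems of disks which stay smoothly non-isotopic after $k$ stabilizations.

The obstruction resembles the filtered special cycles of equivariant instanton Floer theory. It counts almost flat solutions of a perturbed anti-self-duality equation, and it is evaluated at the trivial connection.
\end{abstract}

\tableofcontents

\section{Introduction}

Many differences between smooth and topological $4$-manifolds disappear under \emph{stabilization}, that is, connected sum with $S^2\times S^2$. The first result of this kind is due to Wall \cite{Wall}. Its analogue for mapping class groups is due to Kreck and Quinn \cite{Kreck,Quinn}, with a correction in \cite{GGHKP}. It was extended to manifolds with boundary by Saeki \cite{Saeki} and by Orson and Powell \cite{OP}.

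To state it, let $W$ be a compact, oriented, simply connected smooth $4$-manifold whose boundary is empty or an integer homology sphere. Write $\Diff_\partial(W)$ for the group of orientation-preserving diffeomorphisms that are the identity near $\partial W$. All isotopies are relative to the boundary. If $\varphi\in\Diff_\partial(W)$ acts trivially on $H_2(W;\Z)$, then $\varphi$ is topologically isotopic to the identity \cite{Perron,Quinn,OP}, and
\[
 \varphi\,\#\,\id\in \Diff_\partial\big(W\,\#_k\,S^2\times S^2\big)
\]
is smoothly isotopic to the identity for large $k$. We call such a $\varphi$ \emph{exotic} if it is not itself smoothly isotopic to the identity. The theorem gives no bound on $k$.

\begin{ques}\label{ques}
Is there a number $k$ such that every exotic diffeomorphism becomes smoothly isotopic to the identity after $k$ stabilizations?
\end{ques}

The first exotic diffeomorphisms were found by Ruberman \cite{Ruberman}, and for examples of this type one stabilization suffices \cite{AKMR}. Lin showed that the Dehn twist on $K3\#K3$ survives one stabilization \cite{Lin}. Examples with boundary were given by Konno, Mallick and Taniguchi \cite{KMT}. To our knowledge, the strongest result so far is that of Kang, Park and Taniguchi \cite{KPT}, who found an exotic diffeomorphism of a contractible manifold that survives two stabilizations. These lower bounds all come from equivariant Seiberg--Witten theory. See \cite{Konno} for a survey.

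\subsection*{Exotic diffeomorphisms and stabilization}

We use instantons to answer Question \ref{ques} in the negative.

\begin{thm}\label{thm:main}
For every $k$, there is a compact simply connected $4$-manifold $W$, bounded by an integer homology sphere, and an exotic diffeomorphism $\varphi$ of $W$ such that $\varphi\,\#\,\id$ is not smoothly isotopic to the identity on $W\#_k\,S^2\times S^2$.
\end{thm}

This is a consequence of the following more precise statement. Connected sums are taken in a collar of the boundary on which $\varphi$ is the identity.

\begin{thm}\label{thm:precise}
Let $k\geq 1$ and $n\geq 3k+5$. There is a compact, oriented, simply connected $4$-manifold $W$ with $b_2(W)=6n$, bounded by an integer homology sphere, and $\varphi\in \Diff_\partial(W)$, such that the following hold:
\begin{itemize}
\item[(i)] $\varphi$ is topologically isotopic to the identity;
\item[(ii)] for every closed, oriented, simply connected $4$-manifold $M$ with $b^+(M)\leq k$, there is a homomorphism $\chi:\pi_0\Diff_\partial(W\#M)\to\Z/2$ with $\chi(\varphi\,\#\,\id)=1$.
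\end{itemize}
\end{thm}

There is no restriction on $b^-(M)$, and $M$ need not be spin. The boundary of $W$ is essential to the proof, and we do not settle Question \ref{ques} for closed manifolds. Unlike the example of \cite{KPT}, our manifolds are not contractible.

\subsection*{An application to surfaces}

In a closed simply connected $4$-manifold, two connected surfaces of the same genus, in the same non-characteristic homology class and with simply connected complements, become isotopic after one stabilization of the ambient manifold \cite{AKMRS}. Exotic surfaces in manifolds with boundary that survive one such stabilization appear in \cite{LM,HKM}. For disconnected surfaces we obtain the following.

\begin{cor}\label{cor:disks}
For $W$ and $\varphi$ as constructed in Theorem \ref{thm:precise}, there is a union $\Delta\subset W$ of $n$ disjoint properly embedded disks with simply connected complement such that $\Delta$ and $\varphi(\Delta)$ are topologically isotopic in $W$, but are not smoothly isotopic in $W\#_k\,S^2\times S^2$.
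\end{cor}

\subsection*{Special cycles and small energy}

Our method takes the idea of an energy window from the Chern--Simons filtration, and resembles the \emph{filtered special cycles} of Daemi, Imori, Sato, Scaduto and Taniguchi \cite{DISST}, which build on \cite{Fr02,Daemi,NST}. A filtered special cycle is an equivariant chain with two features. Its leading term at the reducible connection is prescribed. Its boundary need not vanish, but is invisible within a window of Chern--Simons values. The information it carries is therefore preserved by cobordisms of small energy.

Analogues of these two features appear directly on a closed $4$-manifold $Z=Q\cup (W\#M)$, for a suitable cap $Q$. No Floer homology is needed. On the trivial $SU(2)$-bundle we study an equation
\[
 F_A^+=\sigma_\xi(A),
\]
where $\sigma_\xi$ is supported in $Q$ and $\xi$ ranges over an $SO(3)$-manifold with boundary. The perturbation creates prescribed holonomy around certain loops in $Q$, at a very small cost in energy. On the boundary of the parameter space these holonomies fail to commute, which would require more energy than is available. Thus there are no solutions on the boundary, whatever the metric on $W\#M$. Counting solutions along paths of metrics then defines $\chi$. For the particular paths arising from $\varphi$, we can shrink $\xi$ to zero and read off the count at the trivial connection. There, each positive direction in $H^2(M)$ contributes a factor of the class $w_3\in H^3(BSO(3);\Z/2)$, which is not nilpotent.

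Several other ingredients have precedents. The relation between $b^+$ and mod $2$ characteristic classes goes back to Donaldson \cite{Don86} and Fintushel--Stern \cite{FS93}. It underlies Fr\o yshov's invariant $q_3$ \cite{Fr23}, and the inequality for $q_3$ with which Daemi, Liu and Miller Eismeier bound Dehn surgery numbers \cite{DLM}. Compactness from small energy is used in \cite{FS85,Furuta}, holonomy perturbations in \cite{Don87,Floer}, and counts over paths of metrics in \cite{Ruberman}. Our building blocks differ by an exchange of zeros and dots, as in Akbulut's cork \cite{Akbulut}. The main new ingredients are the holonomy estimate of Proposition \ref{prop:holonomy} and the family of parameters built in Section \ref{sec:linking}.

\subsection*{Organization}

The manifolds $W$ and $Q$ and the diffeomorphism $\varphi$ are constructed in Section \ref{sec:topology}. Section \ref{sec:analysis} contains the estimates for the perturbed equation. In Section \ref{sec:invariant} we define the count of solutions and compute it for a class of paths of metrics. The results stated above are proved in Section \ref{sec:applications}.

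\section{Construction of the diffeomorphisms}\label{sec:topology}

In this section we build a $4$-manifold $T$ which splits off $S_n:=\#_n\,S^2\times S^2$ in two ways. Passing this summand back and forth between two copies of the construction produces the diffeomorphism. Everything depends on $n$ and on an even integer $N>0$, to be chosen in Section \ref{sec:count}.

\subsection{A link of commutators}

Let $L_a\cup L_b$ be the closure of the trivial braid on $2n$ strands, where $L_a$ and $L_b$ each have $n$ components. Choose disjoint arcs in the braid disk from a basepoint on its boundary to the $2n$ punctures. These determine meridians $a_1,\dots,a_n$ of $L_a$ and $b_1,\dots,b_n$ of $L_b$, which freely generate the link group.

Choose $n^2$ disjoint horizontal slabs of the braid, indexed by pairs $(i,j)$. In the slab $(i,j)$, take the ball lying over a neighborhood of the arcs defining $a_i$ and $b_j$. It contains just two strands. Let $c_{ij}$ be the curve in this ball which forms the Borromean tangle with them. Then:
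\begin{itemize}
\item[(i)] $c_{ij}$ represents the conjugacy class of $[a_i,b_j]$;
\item[(ii)] $c_{ij}$ bounds a disk in its slab that misses $L_a$, and another that misses $L_b$.
\end{itemize}
Let $U_0$ be the $4$-manifold obtained by dotting $L_a\cup L_b$ and attaching a $(-1)$-framed $2$-handle along each $c_{ij}$. Thus $a_i$ commutes with $b_j$ in $\pi_1(U_0)$. Let $Q_0$ be obtained from $U_0$ by attaching $N$-framed $2$-handles along small meridians of the $2n$ dotted circles. These cancel the $1$-handles. The $c_{ij}$ have linking number zero with each other and with the dotted circles. Hence $Q_0$ is simply connected and negative definite.

Now blow down the unlink $\bigcup c_{ij}$, and keep the names $L_a$, $L_b$ for the resulting links in $S^3$. By (ii), each of $L_a$ and $L_b$ is still an unlink, and linking numbers and framings are unchanged. Let $T$ be obtained from $B^4$ by attaching $0$-framed $2$-handles along $L_a\cup L_b$ and $N$-framed $2$-handles along the $2n$ meridians. Then $\partial T=\partial Q_0$. The intersection form of $T$ is a sum of $2n$ copies of
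\[
 \begin{bmatrix}0&1\\1&N\end{bmatrix},
\]
so $\partial T$ is an integer homology sphere. There is an orthogonal splitting $H_2(T)=H_a\oplus H_b$, where $H_x$ is spanned by the handles attached along $L_x$ and its meridians.

Since $L_b$ is an unlink and $N$ is even, the $0$-handle of $T$ together with the handles spanning $H_b$ is a punctured copy of $S_n$. Replacing it by a $4$-ball gives a manifold $T_a$ with the same boundary as $T$. It consists of a $0$-handle and the $2$-handles spanning $H_a$. Define $T_b$ symmetrically. We fix the resulting identifications
\begin{equation}\label{eq:twosplittings}
 T_a\,\#\,S_n\;=\;T\;=\;T_b\,\#\,S_n ,
\end{equation}
in which the sums are taken inside the $0$-handles. Under the first, $H_2(S_n)=H_b$, and so its orthogonal complement $H_2(T_a)$ is $H_a$. Under the second, $H_2(S_n)=H_a$ and $H_2(T_b)=H_b$.

\subsection{Moving a summand around a square}

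All boundary sums below are taken at one fixed $3$-ball in $S^3$, disjoint from the attaching regions. Objects belonging to the second factor of a boundary sum are marked with a prime.

Let $x,y\in\{a,b\}$. By \eqref{eq:twosplittings}, both $T\natural T_y$ and $T_x\natural T$ are copies of $(T_x\natural T_y)\#S_n$. They differ in which $0$-handle contains the summand $S_n$. Sliding it along an arc in the union of the two $0$-handles gives a diffeomorphism
\[
 f_{xy}:T\natural T_y\longrightarrow T_x\natural T .
\]
It is the identity near the boundary, and near all $2$-handles of $T_x\natural T_y$. Let $\varphi_0$ be the composition
\begin{equation}\label{eq:square}
 T\natural T_b\xrightarrow{\;f_{bb}\;}T_b\natural T\xrightarrow{\;f_{ba}^{-1}\;}T\natural T_a\xrightarrow{\;f_{aa}\;}T_a\natural T\xrightarrow{\;f_{ab}^{-1}\;}T\natural T_b .
\end{equation}

\begin{defn}\label{defn:W}
Set $W:=-(T\natural T_b)$ and $\varphi:=\varphi_0^3\in\Diff_\partial(W)$.
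\end{defn}

The manifold $W$ is simply connected, with $b^+(W)=b^-(W)=3n$.

\begin{lem}\label{lem:top}
The diffeomorphism $\varphi$ is topologically isotopic to the identity.
\end{lem}

\begin{proof}
Use \eqref{eq:twosplittings} to identify each of $H_a,H_b,H_a',H_b'$ with $H_2(S_n)$. The second homology of each manifold in \eqref{eq:square} is the sum of three of these blocks. Each arrow fixes two blocks and moves the third by the identity of $H_2(S_n)$. In order, the moves are
\[
 H_a\to H_a',\qquad H_b'\to H_a,\qquad H_b\to H_b',\qquad H_a'\to H_b .
\]
Thus $\varphi_0$ induces the cyclic permutation $H_a\to H_b\to H_b'\to H_a$, and $\varphi$ acts trivially on $H_2(W)$. The claim follows from the theorem of \cite{OP} recalled in the introduction.
\end{proof}

We also need the following pieces. Set $U:=U_0\natural U_0$ and $Q:=Q_0\natural Q_0$, so that $\partial Q=-\partial W$. Fix a basepoint $x_0$ in the interior of $U$, and let
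\[
 \Gamma:=\{a_i,\,b_i,\,a_i',\,b_i' \mid 1\leq i\leq n\}\subset\pi_1(U,x_0).
\]
For $\gamma\in\Gamma$, let $K_\gamma$ be the $0$-framed $2$-handle of $T\natural T$ whose attaching circle has meridian $\gamma$. In the closed manifold $Q\cup-(T\natural T)$, the handle $K_\gamma$ meets $Q$ in a solid torus in $\partial U$. For $J\subset \Gamma$, put
\[
 U_J:=U\cup\bigcup_{\gamma\in J}K_\gamma,\qquad Q_J:=Q\cup\bigcup_{\gamma\in J}K_\gamma .
\]
The cocore of $K_\gamma$ shows that each $\gamma\in J$ is null-homotopic in $U_J$. Note that $U_J$ does not depend on $N$.

\section{Instantons of small energy}\label{sec:analysis}

We now give $Q$ a metric in which each $N$-framed handle is a tube of length $N$, and we perturb the anti-self-duality equation along these tubes. The estimates of this section use the metric only on $Q$ or $Q_J$. We identify $SU(2)$ and $\su$ with the unit and the imaginary quaternions, and use Euclidean norms throughout.

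\subsection{Long 2-handles}

Fix $R\geq 1$, and let $D=\{z=re^{i\psi}\in\mathbb C\mid r\leq R+2\}$. Consider
\[
 \TT:=\R\times(\R/2\pi\Z)\times D
\]
with coordinates $(s,t,z)$ and the product orientation. Put $\alpha:=d\psi-s\,dt$, and give $\TT$ the metric
\[
 ds^2+dt^2+|dz-isz\,dt|^2=ds^2+dt^2+dr^2+r^2\alpha^2 .
\]
Both $\alpha$ and the metric are invariant under $\Phi(s,t,z)=(s+1,t,e^{it}z)$. We write $\TT[s_0,s_1]$ for the part where $s_0\leq s\leq s_1$, and call $\{z=0\}$ the \emph{core}.

Let $f(r)$ be $e^{-r^2/2}$ times a cutoff function which is $1$ for $r\leq R$, is $0$ for $r\geq R+1$, and has slope at most $2$ in absolute value. Define
\[
 \beta:=-\frac{f}{2\pi}\,\alpha,\qquad h:=d\beta=\frac1{2\pi}\big(f\,ds\wedge dt-f'\,dr\wedge\alpha\big).
\]
The form $\beta$ has size $O(1/r)$ along the core, so it is locally in $L^{6/5}$. The form $h$ extends smoothly over the core. Where $r\leq R$ we have $f'=-rf$, and so $h$ is self-dual there. The decay of the Gaussian gives
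\begin{equation}\label{eq:eta}
 \eta(R):=\|h^-\|_{L^2(\TT[0,1])}\longrightarrow 0\qquad\text{as }R\to\infty .
\end{equation}
Let $\zeta(s,t)$ be a compactly supported smooth function. Let $\ba$ be an $L^6_1$ one-form defined near the support of $\zeta\beta$, and smooth near the core. Applying Stokes' theorem to $\zeta\,d\ba\wedge\beta$ on $\{r\geq r_0\}$ and letting $r_0\to0$ gives
\begin{equation}\label{eq:stokes}
 \int_{\mathrm{core}}\zeta\,d\ba=\int_{\TT}d\ba\wedge(\zeta h+d\zeta\wedge\beta).
\end{equation}

For each $\gamma\in\Gamma$, consider the attaching region in $\partial U$ of the corresponding $N$-framed handle. Identify a collar of it in $U$ with $\TT[-2,0]$, preserving orientations, so that the core circle at $s=0$ is the oriented attaching circle and the product framing is the $0$-framing. Extend the metrics on these collars to a metric on $U_\Gamma$. Also fix a metric on a cap $D^2\times D$ in which a collar of $\partial D^2\times D$ is isometric to $\TT[0,2]$. These choices depend on $R$, but not on $N$.

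Now attach $\TT[0,N]$ to each collar, and glue on the cap by $\Phi^N$. This attaches a $2$-handle. The section $z=1$ becomes $e^{-iNt}$ in the coordinates of the cap, and so extends over the cap with $N$ positive zeros. The framing is therefore $N$, and we have obtained metrics on $Q$ and on each $Q_J$.

\begin{defn}
Let $Z$ be a closed, oriented, simply connected $4$-manifold containing $Q$. A metric on $Z$ is \emph{admissible} if it restricts to the above metric on $Q$. It is \emph{$J$-admissible} if, in addition, the inclusion of $Q$ extends to an isometric embedding of $Q_J$.
\end{defn}

\subsection{The perturbed equation}

We work with $L^6_1$ connections $A$ on the trivial $SU(2)$-bundle over $Z$. These are continuous, so parallel transport is defined. For each $\gamma$, choose a path in $U$ from $x_0$ to the point $(0,0,0)$ of the corresponding tube, such that the core circle at $s=0$, based by this path, represents $\gamma$. Write $\hol_\gamma(A)$ for the holonomy of this based loop.

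Define a frame $\tau$ on the tube as follows. Transport the standard frame at $x_0$ along the chosen path, and then along the segments
\[
 (0,0,0)\to(s,0,0)\to(s,t,0)\to(s,t,z),\qquad 0\leq t<2\pi .
\]
This frame may be discontinuous along $t=0$. Write $F^\tau$ for the curvature of $A$ in the frame $\tau$.

Let $\omega$ be the product of $h$ with a bump function supported in the set where $0<s<1$, $0<t<2\pi$ and $\frac12<r<1$. Normalize it so that $\int\omega\wedge h=1$. It is self-dual and independent of $R$. On the tube of $\gamma$, set
\[
 \omega_\gamma:=\frac1N\sum_{m=0}^{N-1}\Phi^m_*\omega .
\]
For $\xi=(\xi_\gamma)\in\su^\Gamma$, let $\sigma_\xi(A)$ be the self-dual form which equals $\xi_\gamma\otimes\omega_\gamma$ in the frame $\tau$ on the tube of $\gamma$, and is zero elsewhere. Our equation is
\begin{equation}\label{eq:main}
 F_A^+=\sigma_\xi(A).
\end{equation}
It is gauge invariant when gauge transformations act on $\xi$ through their value at $x_0$. Parallel transport depends smoothly on a connection in the $C^0$ topology, and $L^6_1\subset C^0$ is compact. Hence $\sigma$ is a smooth map to $L^6$ with compact derivative.

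Since the bundle is trivial, the Chern--Weil formula shows that every solution satisfies
\begin{equation}\label{eq:energy}
 \|F_A^-\|_{L^2(Z)}=\|F_A^+\|_{L^2(Z)}=\|\omega\|_{L^2}\frac{|\xi|}{\sqrt N},\qquad \|F^+_A\|_{L^\infty}\leq\|\omega\|_{L^\infty}\frac{|\xi|}{N}.
\end{equation}
For a region $\Omega$, write $e(\Omega):=\|F_A\|_{L^2(\Omega)}+\|F_A^+\|_{L^\infty(\Omega)}$. We recall the standard consequences of a bound on this quantity.

\begin{lem}\label{lem:local}
Let $\Omega$ be a compact oriented Riemannian $4$-manifold. In each statement below there are $\varepsilon,C>0$, depending only on the given data, such that the conclusion holds for all connections with $e(\Omega)\leq\varepsilon$.
\begin{itemize}
\item[(i)] Suppose $\Omega$ is a ball and $\Omega'$ is a compact domain in its interior. Then $A$ has a connection form $\ba$ with
\[
\|\ba\|_{L^6_1(\Omega')}+\|\ba\|_{C^0(\Omega')}\leq Ce(\Omega).
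\]
If $F_A^+$ vanishes on a given open subset of the interior, then $\ba$ is smooth there, and $\|\ba\|_{C^1}\leq Ce(\Omega)$ on any given compact part of that subset. The same constants serve for all nearby metrics.
\item[(ii)] If a given loop $c$ is null-homotopic in the interior of $\Omega$, then $|\hol_c(A)-1|\leq Ce(\Omega)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), identify $\Omega$ with a Euclidean ball. Uhlenbeck's theorem \cite{Uh} gives a gauge with $d^*\ba=0$ in the Euclidean metric and $\|\ba\|_{L^2_1}\leq C\|F_A\|_{L^2}$. The operator $d^*\oplus d^+$ is elliptic, although its two terms use different metrics, because a non-zero decomposable $2$-form is never anti-self-dual. For a cutoff function $\zeta$ we obtain
\[
 \|\zeta\ba\|_{L^3_1}\leq C\big(\|F_A^+\|_{L^3}+\|\ba\|_{L^3}+\|\ba\|_{L^4}\|\zeta\ba\|_{L^{12}}\big).
\]
Since $L^3_1\subset L^{12}$, the last term can be absorbed when $\varepsilon$ is small. This bounds $\ba\wedge\ba$ in $L^6$ on interior domains. A second application of the elliptic estimate bounds $\ba$ in $L^6_1\subset C^0$. Where $F_A^+=0$, the bootstrapping continues.

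For (ii), subdivide a null-homotopy to write $c$ as a product of conjugates of finitely many loops, each contained in a ball. Apply (i), and use that $|q-1|$ is conjugation invariant and subadditive on $SU(2)$.
\end{proof}

\begin{lem}\label{lem:compact}
The following holds for all $N$ larger than an absolute constant. For any $Z$ and any compact family of admissible metrics on it, the space of solutions of \eqref{eq:main} with $|\xi|\leq1$ is compact modulo gauge.
\end{lem}

\begin{proof}
Let $\varepsilon$ be the constant of Lemma \ref{lem:local}(i) for the Euclidean unit ball and the concentric ball of radius $\frac12$. By \eqref{eq:energy}, $\|F_A\|_{L^2(Z)}\leq\varepsilon/2$ for large $N$. Cover $Z$ by small balls. Rescaling one to unit size makes it nearly Euclidean, preserves $\|F_A\|_{L^2}$, and makes $\|F_A^+\|_{L^\infty}$ as small as we wish. Hence $F_A$ is uniformly bounded in $L^6(Z)$.

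By \cite{Uh}, a sequence of solutions has a subsequence which, after gauge transformations, converges weakly in $L^6_1$ and hence uniformly. We may assume that the metrics and the parameters converge, and that the connections are in Coulomb gauge relative to the limit \cite{We}. The quadratic term and the perturbation in \eqref{eq:main} then converge uniformly. The elliptic estimate gives convergence in $L^6_1$.
\end{proof}

\subsection{Holonomy around a long handle}

The curvature of a solution has size $|\xi|/\sqrt N$. Nevertheless, its holonomy around $\gamma$ is approximately $1+\xi_\gamma$.

\begin{prop}\label{prop:holonomy}
For each $R$, there are $C$ and $N_0$ with the following property. If $N\geq N_0$ and $|\xi|\leq1$, then every solution of \eqref{eq:main}, for every $Z$ and every admissible metric, satisfies
\[
 |\hol_\gamma(A)-1-\xi_\gamma|\leq\Big(\|\omega\|_{L^2}\,\eta(R)+C|\xi|+\frac{C}{\sqrt N}\Big)|\xi|\qquad\text{for all }\gamma\in\Gamma .
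\]
\end{prop}

\begin{proof}
We work in the tube of $\gamma$. All constants, including those implied by $O(\cdot)$, may depend on $R$ but not on $N$, $Z$ or the metric. For $0\leq m\leq N$, put $e_m:=e(\TT[m-2,m+2])$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sum}
 e_m\leq \frac{C|\xi|}{\sqrt N},\qquad \sum_{m=0}^Ne_m\leq C|\xi| .
\end{equation}
The regions $\TT[m-2,m+2]$ are isometric under powers of $\Phi$. For large $N$, Lemma \ref{lem:local} therefore applies in all of them with the same constants. Since $F_A^+=0$ for $r<\frac12$, we have $|F_A|\leq Ce_m$ on the core of $\TT[m-1,m+1]$.

\medskip
\emph{Step 1: Holonomy as an integral over the core.}
Let $q(s)$ be the holonomy around the core circle at $s$, in the frame $\tau(s,0,0)$. Then $q(0)=\hol_\gamma(A)$. On the core, the connection form in the frame $\tau$ has no $dt$ component. Its $ds$ component vanishes at $t=0$ and equals $q^{-1}q'$ at $t=2\pi$. Therefore
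\[
 q^{-1}q'=-\int_0^{2\pi}F^\tau(\partial_s,\partial_t)\,dt .
\]
The circle at $s=N$ is null-homotopic in the union of the cap and $\TT[N-2,N]$, whose geometry is independent of $N$. Lemma \ref{lem:local}(ii) gives $|q(N)-1|\leq C|\xi|/\sqrt N$. By \eqref{eq:sum}, we get
\begin{equation}\label{eq:qsmall}
 |q(s)-1|\leq C|\xi|\qquad\text{for }-1\leq s\leq N+1 .
\end{equation}
Integrating the differential equation and using \eqref{eq:sum} and \eqref{eq:qsmall} now gives
\begin{equation}\label{eq:step1}
 \hol_\gamma(A)-1=\int_{\mathrm{core}\,\cap\,\TT[0,N]}F^\tau+O\Big(|\xi|^2+\frac{|\xi|}{\sqrt N}\Big).
\end{equation}

\emph{Step 2: Comparison of frames.}
Cover the circle by the interiors of two closed arcs $I_1,I_2$. Set
\[
 \Omega'_{m,l}:=[m-1,m+1]\times I_l\times\{r\leq R+1\}.
\]
Apply Lemma \ref{lem:local}(i) on a slightly larger ball, chosen compatibly with $\Phi$. This gives a frame on $\Omega'_{m,l}$ with connection form $\ba_{m,l}$. After a constant gauge transformation, it agrees with $\tau$ at one point. We claim that the two frames then differ by $O(|\xi|)$ on all of $\Omega'_{m,l}$.

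Indeed, the values of $\tau$ at two points of $\Omega'_{m,l}$ are related by transport along a radial segment, a path in the core of $\TT[m-1,m+1]$, and another radial segment. The middle path differs from the straight segment in $[m-1,m+1]\times I_l$ by at most one circuit of the core and a homotopy of bounded area in the core. By \eqref{eq:qsmall}, replacing it with the straight segment changes the transport by $O(|\xi|)$. The new path has bounded length and lies in $\Omega'_{m,l}$, where $|\ba_{m,l}|\leq Ce_m$. This proves the claim.

Consequently, on $\Omega'_{m,l}$ we have the pointwise bound
\[
 |F^\tau-d\ba_{m,l}|\leq C|\xi|\,|F_A|+Ce_m^2 .
\]
The right side is $O(|\xi|e_m)$, both in $L^6(\Omega'_{m,l})$ and uniformly on the core.

\medskip
\emph{Step 3: Replacing the core by $h$.}
Choose a partition of unity $\{\zeta_{m,l}(s,t)\}$ on $\R\times S^1$, indexed by $m\in\Z$ and $l=1,2$, with $\zeta_{m,l}(s,t)=\zeta_{0,l}(s-m,t)$ supported in $[m-1,m+1]\times I_l$. Apply \eqref{eq:stokes} to $\zeta_{m,l}$ and $\ba_{m,l}$. Since $\beta$ is locally in $L^{6/5}$, Step 2 yields
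\[
 \int_{\mathrm{core}}\zeta_{m,l}F^\tau=\int_\TT F^\tau\wedge(\zeta_{m,l}\,h+d\zeta_{m,l}\wedge\beta)+O(|\xi|e_m).
\]
Sum over $l$ and over $0\leq m\leq N$. The errors add up to $O(|\xi|^2)$, by \eqref{eq:sum}. The sum of the cutoff functions is $1$ on $\TT[0,N]$, and the integrals outside this region are $O(e_0+e_N)$. Hence
\begin{equation}\label{eq:step3}
 \int_{\mathrm{core}\,\cap\,\TT[0,N]}F^\tau=\int_{\TT[0,N]}F^\tau\wedge h+O\Big(|\xi|^2+\frac{|\xi|}{\sqrt N}\Big).
\end{equation}

Finally, the self-dual part of $F^\tau$ is $\xi_\gamma\otimes\omega_\gamma$, which contributes exactly $\xi_\gamma$ to the integral on the right. By \eqref{eq:energy}, the anti-self-dual part contributes at most
\[
 \|F_A^-\|_{L^2}\,\|h^-\|_{L^2(\TT[0,N])}=\|\omega\|_{L^2}\frac{|\xi|}{\sqrt N}\cdot\sqrt N\,\eta(R).
\]
Combining this with \eqref{eq:step1} and \eqref{eq:step3} completes the proof.
\end{proof}

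Relations among the loops $\gamma$ now give restrictions on $\xi$. For $J\subset\Gamma$, write $\xi_J=(\xi_\gamma)_{\gamma\in J}$.

\begin{cor}\label{cor:relations}
For every $\delta>0$, there exist $R$ and $\rho\in(0,\frac12)$ such that the following holds for all large $N$. Let $A$ be a solution with $|\xi|\leq2\rho$, for any $Z$ and any admissible metric.
\begin{itemize}
\item[(i)] If the metric is $J$-admissible, then $|\xi_J|\leq\frac12|\xi|$.
\item[(ii)] For all $i,j$, we have $|[\xi_{a_i},\xi_{b_j}]|<\delta\rho^2$ and $|[\xi_{a'_i},\xi_{b'_j}]|<\delta\rho^2$.
\end{itemize}
\end{cor}

\begin{proof}
Take $\delta'>0$ with $24\delta'<\delta$ and $2\sqrt n\,\delta'<\frac12$. By \eqref{eq:eta} and Proposition \ref{prop:holonomy}, we can choose first $R$, and then $\rho$, so that for all large $N$,
\[
 |\hol_\gamma(A)-1-\xi_\gamma|\leq\delta'|\xi| .
\]
We apply Lemma \ref{lem:local}(ii) to the union of $U_J$ with the pieces $\TT[0,2]$ of the tubes. The geometry of this region is independent of $N$.

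For (i), we obtain $|\hol_\gamma(A)-1|\leq C|\xi|/\sqrt N$ for $\gamma\in J$. Thus $|\xi_J|\leq2\sqrt n\,(\delta'+C/\sqrt N)|\xi|$, which gives the claim for large $N$.

For (ii), take $J=\emptyset$, and let $p$ and $q$ be the holonomies around $a_i$ and $b_j$. These loops commute in $\pi_1(U)$, so $|pq-qp|\leq C|\xi|/\sqrt N$. On the other hand, $pq-qp=[p-1,q-1]$ differs from $[\xi_{a_i},\xi_{b_j}]$ by at most $6\delta'|\xi|^2$. Hence
\[
 |[\xi_{a_i},\xi_{b_j}]|\leq 24\delta'\rho^2+\frac{2C\rho}{\sqrt N},
\]
which is less than $\delta\rho^2$ for large $N$. The primed case is identical.
\end{proof}

Statement (i) is invariant under scaling of $\xi$, while (ii) says nothing when $|\xi|$ is much smaller than $\rho$. We will use (ii) to define an invariant for all admissible metrics, and (i) to compute it.

\section{Isotopy invariants from almost flat connections}\label{sec:invariant}

Fix $k\geq1$ and $n\geq3k+5$. In this section we choose the family of parameters $\xi$, define the count of solutions along a path of metrics, and evaluate it in the case we need. We write $G=SO(3)$. Equivariant cohomology is taken with $\Z/2$ coefficients, so that $H^*_G(\mathrm{pt})=\Z/2[w_2,w_3]$. The class $w_3$ is the mod $2$ Euler class of the representation $\su$.

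\subsection{An equivariant linking class}\label{sec:linking}

Let $\Sigma\cong S^{3n-1}$ be the unit sphere of $\su^n$. Let $\red\subset\Sigma$ consist of the tuples whose entries span a line. It is a closed submanifold, diffeomorphic to $(S^2\times S^{n-1})/\pm1$, of codimension $2n-2$. Its complement $\irr$ is therefore $(2n-4)$-connected. The group $G$ acts freely on $\irr$, and no non-zero element of $\su$ commutes with all entries of a tuple in $\irr$. Let
\[
 \ell\in H_G^{3n-1}(\Sigma\times\Sigma)
\]
be the class dual to the antidiagonal $\{(u,-u)\}$.

\begin{lem}\label{lem:linking}
The restriction of $w_3^k\,\ell$ to $\irr\times\irr$ is non-zero.
\end{lem}

\begin{proof}
Suppose it is zero. By the Gysin sequence, the restriction of $w_3^k\ell$ to $\irr\times\Sigma$ is then the push-forward of a class
\[
 \nu\in H_G^{3k+n+1}(\irr\times\red).
\]
Integrate along the fibers of the projection to $\irr$. The antidiagonal is a section of this projection, so
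\[
 w_3^k=\int_{\red}\nu\;\in H^{3k}_G(\irr).
\]
Since $3k+n+1\leq2n-4$, the connectivity of $\irr$ shows that $\nu$ is pulled back from some $\nu_0\in H_G^*(\red)$. The representation $\su^n$ has a nowhere vanishing equivariant section over $\red$, so $w_3^n\nu_0=0$. Thus $\int_{\red}\nu_0$ is annihilated by $w_3^n$ in the polynomial ring $H^*_G(\mathrm{pt})$, and must vanish. It follows that $w_3^k=0$ in $H^*_G(\irr)$. This is impossible, because $H^*_G(\mathrm{pt})\to H^*_G(\irr)$ is injective in degrees up to $2n-4$.
\end{proof}

The quotient $(\irr\times\irr)/G$ is a manifold. By Thom's theorem \cite{Thom}, each of its mod $2$ homology classes is represented by a map from a closed manifold. We may therefore fix a closed manifold $B$ of dimension $3(n+k)-1$, a principal $G$-bundle $P\to B$, and a smooth equivariant map
\begin{equation}\label{eq:testcycle}
 (u,u'):P\to\irr\times\irr\qquad\text{with}\qquad\big\langle (u,u')^*(w_3^k\,\ell),[B]\big\rangle=1 .
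\end{equation}
We take this map transverse to the antidiagonal. We also view $u$ and $u'$ as sections of $E^{\oplus n}$, where $E:=P\times_G\su$.

Let $\DD$ be the closed unit ball of $\su^n\oplus\su^n$. Our parameter space is $P\times\DD$, with the equivariant map
\[
 \Xi:P\times\DD\to\su^\Gamma,\qquad \Xi(p,v,v')=\big(u(p),\,v,\,u'(p),\,v'\big).
\]
The four entries are indexed by the $a_i$, $b_i$, $a'_i$ and $b'_i$, respectively. Note that $|\Xi|\leq\sqrt3$. By compactness, there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
 \max_{i,j}\,\max\big\{|[u_i(p),v_j]|,\ |[u'_i(p),v'_j]|\big\}\geq\delta\qquad\text{on }P\times\partial\DD .
\end{equation}

\subsection{Counting solutions}\label{sec:count}

For this $\delta$, fix $R$, $\rho$ and an even integer $N$ for which Corollary \ref{cor:relations} and Lemma \ref{lem:compact} hold. These choices depend only on $n$, $k$ and \eqref{eq:testcycle}. They complete the definition of $W$, $\varphi$ and $Q$.

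Let $Z\supset Q$ be closed, oriented and simply connected, with $b^+(Z)=3n+k$. Consider the equation
\begin{equation}\label{eq:family}
 F_A^+=\sigma_{\rho\,\Xi(p,v,v')}(A)
\end{equation}
for a connection $A$ and a point $(p,v,v')\in P\times\DD$. Call an admissible metric \emph{empty} if \eqref{eq:family} has no solutions for it.

\begin{lem}\label{lem:empty}
For any admissible metric, \eqref{eq:family} has no solutions with $(v,v')\in\partial\DD$. If $J$ contains all the $a_i$, or all the $a'_i$, then every $J$-admissible metric is empty.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:delta} and Corollary \ref{cor:relations}(ii). For the second, a solution would have $|\xi_J|\geq\rho>\frac12|\xi|$, contrary to Corollary \ref{cor:relations}(i).
\end{proof}

Let $\mathcal A$ be the space of $L^6_1$ connections and $\mathcal G$ the group of $L^6_2$ gauge transformations. The group $\mathcal G$ acts on $P\times\DD$ through its value at $x_0$. Since $G$ acts freely on $P$, every point of $\mathcal A\times P\times\DD$ has stabilizer $\pm1$, even when the connection is reducible.

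For a path $g_t$ of admissible metrics, \eqref{eq:family} is thus the zero set of a Fredholm section over the Banach manifold
\[
 [0,1]\times(\mathcal A\times P\times\DD)/\mathcal G .
\]
Modulo based gauge transformations, the anti-self-duality operator on the trivial bundle has index $-3b^+(Z)$. So our section has index
\[
 1+\dim B+\dim\DD-3b^+(Z)=3(n+k)+6n-3(3n+k)=0 .
\]
Its zero set is compact, by Lemma \ref{lem:compact}. If $g_0$ and $g_1$ are empty, it also avoids the boundary, by Lemma \ref{lem:empty}. Such a section has a mod $2$ Euler number, obtained by counting the zeros of a small transverse perturbation. This number is unchanged under homotopies whose total zero set is compact and avoids the boundary, and under finite-dimensional reduction. See \cite[Chapter 4]{DK}.

\begin{defn}
For empty metrics $g_0$ and $g_1$, let $\#(g_0,g_1)\in\Z/2$ be this Euler number.
\end{defn}

Admissible metrics form a convex set, so $\#(g_0,g_1)$ does not depend on the path. For empty metrics $g_0,g_1,g_2$, and any diffeomorphism $f$ which is the identity on $Q$, we have
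\begin{equation}\label{eq:formal}
 \#(g_0,g_2)=\#(g_0,g_1)+\#(g_1,g_2),\qquad \#(f^*g_0,f^*g_1)=\#(g_0,g_1).
\end{equation}

\begin{prop}\label{prop:chi}
Write $Z=Q\cup X$, and let $g$ be an empty metric. Extend elements of $\Diff_\partial(X)$ by the identity on $Q$. Then $\chi(f):=\#(g,f^*g)$ defines a homomorphism $\chi:\pi_0\Diff_\partial(X)\to\Z/2$.
\end{prop}

\begin{proof}
By \eqref{eq:formal}, $\chi$ is a homomorphism on $\Diff_\partial(X)$. If $f_t$ is an isotopy from the identity to $f$, then $f_t^*g$ is a path of empty metrics, and so $\chi(f)=0$.
\end{proof}

\subsection{Computation at the reducible}

Let $J_*=\{b_i,b_i'\}_{i=1}^n$, and put $J_0=J_*\cup\{a_i\}_{i=1}^n$ and $J_1=J_*\cup\{a'_i\}_{i=1}^n$.

\begin{prop}\label{prop:compute}
Let $g_t$ be a path of $J_*$-admissible metrics on $Z$ such that $g_0$ is $J_0$-admissible and $g_1$ is $J_1$-admissible. Then $\#(g_0,g_1)=1$.
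\end{prop}

\begin{proof}
\emph{Step 1: Scaling.}
Replace $\rho$ in \eqref{eq:family} by $\lambda\rho$, where $0<\lambda\leq1$. If $t=0$, or $t=1$, or $(v,v')\in\partial\DD$, then $|\Xi_J|\geq1>\frac12|\Xi|$ for $J=J_0$, $J_1$ or $J_*$, respectively. By Corollary \ref{cor:relations}(i), there are no solutions on the boundary for any $\lambda$. We may therefore compute the count with $\lambda$ as small as we like.

\medskip
\emph{Step 2: The linearized problem.}
Let $\mathcal H_t$ be the space of real self-dual harmonic forms for $g_t$. Let
\[
 \Lambda_t:\R^\Gamma\to\mathcal H_t
\]
send $x$ to the harmonic projection of $\sum_\gamma x_\gamma\omega_\gamma$. We use the same symbol for its tensor product with $\su$. We claim that
\begin{equation}\label{eq:kernel}
 |x_J|\leq\tfrac12|x|\qquad\text{if $x\in\ker\Lambda_t$ and $g_t$ is $J$-admissible.}
\end{equation}
Indeed, write $\sum_\gamma x_\gamma\omega_\gamma=d^+\ba$ for a real one-form $\ba$. Let $y\in\su$ be small and non-zero. All parallel transports of the connection form $\ba\otimes y$ commute with $y$. It therefore solves \eqref{eq:main} with $\xi=x\otimes y$, and Corollary \ref{cor:relations}(i) applies. Summing over an orthonormal basis of $\su$ shows that \eqref{eq:kernel} also holds for $x\in\su^\Gamma$. In particular, $\Lambda_t\Xi$ does not vanish on the boundary of $[0,1]\times(P\times_G\DD)$.

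Since $Z$ is simply connected, Lemma \ref{lem:compact} and \eqref{eq:energy} show that, as $\lambda\to0$, solutions converge modulo gauge to the trivial connection. Near that connection, the based configuration space is identified $G$-equivariantly with a neighborhood of zero in $\ker d^*$. As $b_1(Z)=0$, the operator $d^+$ maps $\ker d^*$ isomorphically onto the orthogonal complement of $\mathcal H_t\otimes\su$. The implicit function theorem solves this component of \eqref{eq:main} uniquely, with connection form of size $O(|\xi|)$. What remains is a $G$-equivariant equation in $\mathcal H_t\otimes\su$ of the form
\[
 \Lambda_t\xi+O(|\xi|^2)=0 .
\]
Substitute $\xi=\lambda\rho\,\Xi$. For small $\lambda$, the quadratic term can be removed by a homotopy with no zeros on the boundary. Thus $\#(g_0,g_1)$ is the relative Euler number of the section $\Lambda_t\Xi$ of $\mathcal H_t\otimes E$ over $[0,1]\times(P\times_G\DD)$.

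\medskip
\emph{Step 3: Eliminating $v$ and $v'$.}
By \eqref{eq:kernel}, $\Lambda_t$ is injective on $\R^{J_*}$. Hence
\[
 \overline{\mathcal H}_t:=\mathcal H_t/\Lambda_t(\R^{J_*})
\]
has dimension $n+k$. Let $\overline\Lambda_t:\R^n\oplus\R^n\to\overline{\mathcal H}_t$ be the induced map on the coordinates indexed by the $a_i$ and $a_i'$.

Allow $(v,v')$ to range over all of $\su^n\oplus\su^n$. This adds no zeros, because \eqref{eq:kernel} gives $|(v,v')|^2\leq\frac23$ at any zero. The component of $\Lambda_t\Xi$ in $\Lambda_t(\R^{J_*})\otimes E$ is an affine isomorphism as a function of $(v,v')$. Solving for $(v,v')$, we find that $\#(g_0,g_1)$ is the relative Euler number of the section $\overline\Lambda_t(u,u')$ of $\overline{\mathcal H}_t\otimes E$ over $[0,1]\times B$.

\medskip
\emph{Step 4: The boundary values.}
This number depends only on the homotopy classes of the nowhere vanishing sections at $t=0$ and $t=1$. By \eqref{eq:kernel} with $J=J_0$, the equation $\overline\Lambda_0(x,x')=0$ implies $|x|\leq|x'|/\sqrt3$. So $\overline\Lambda_0(\,\cdot\,,0)$ is injective, and $\overline\Lambda_0(u,su')$ vanishes nowhere for $0\leq s\leq1$. We may thus replace the section at $t=0$ by $\overline\Lambda_0(u,0)$. In the same way, $\overline\Lambda_1(0,\,\cdot\,)$ is injective, and we may replace the section at $t=1$ by $\overline\Lambda_1(0,u')$.

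Since $k\geq1$, the space of linear injections $\R^n\to\R^{n+k}$ is connected. We can therefore trivialize $\overline{\mathcal H}$ over $[0,1]$ so that both injections are the standard one. The boundary values are now those of the section
\[
 \big((1-t)u+tu',\;0\big)\quad\text{of}\quad E^{\oplus n}\oplus E^{\oplus k}.
\]
Its first component vanishes transversely along $\{\frac12\}\times B_0$, where $B_0=\{u'=-u\}\subset B$ is dual to $(u,u')^*\ell$. By \eqref{eq:testcycle}, we conclude that
\[
 \#(g_0,g_1)=\big\langle w_3(E)^k,[B_0]\big\rangle=1 .\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

We now apply the invariant $\chi$ to the square \eqref{eq:square}. Three of its sides carry no solutions, and Proposition \ref{prop:compute} applies to the fourth.

\subsection{Exotic diffeomorphisms}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Let $W$ and $\varphi$ be as in Definition \ref{defn:W}, with $N$ as in Section \ref{sec:count}. Part (i) is Lemma \ref{lem:top}. For (ii), we may assume $b^+(M)=k$. Indeed, otherwise we add copies of $\mathbb{CP}^2$ to $M$, and compose $\chi$ with the induced homomorphism of mapping class groups.

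Let $X_1,\dots,X_4$ be the first four manifolds in \eqref{eq:square}, and set
\[
 Z_i:=Q\cup\big((-X_i)\,\#\,M\big).
\]
The sums with $M$ are taken at the same ball near the common boundary of the $X_i$, away from all $2$-handles and from the supports of the slides. Each $Z_i$ is simply connected, and $b^+(Z_i)=3n+k$ because $Q$ is negative definite. The arrows of \eqref{eq:square} extend by the identity to diffeomorphisms $F_i:Z_i\to Z_{i+1}$, with indices modulo $4$.

Give $Z_i$ a metric $\mathsf g_i$ which is the fixed one on $Q$ and on every handle $K_\gamma$ belonging to $X_i$. Each $X_i$ has a factor $T$, so $\mathsf g_i$ is empty by Lemma \ref{lem:empty}. Let $\chi$ be the homomorphism of Proposition \ref{prop:chi} for $Z_1=Q\cup(W\#M)$ and the metric $\mathsf g_1$. By \eqref{eq:formal},
\[
 \chi(\varphi_0\,\#\,\id)=\sum_{i=1}^4\#\big(\mathsf g_i,\,F_i^*\mathsf g_{i+1}\big).
\]

The slide $f_{xy}$ is the identity on the $2$-handles of $T_x\natural T_y$. Hence the straight path from $\mathsf g_i$ to $F_i^*\mathsf g_{i+1}$ consists of $J$-admissible metrics, where for $i=1,2,3,4$ the set $J$ is, respectively,
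\[
 \{b_j,b_j'\}_{j=1}^n,\qquad\{b_j,a_j'\}_{j=1}^n,\qquad\{a_j,a_j'\}_{j=1}^n,\qquad\{a_j,b_j'\}_{j=1}^n .
\]
By Lemma \ref{lem:empty}, the last three paths consist of empty metrics and contribute zero. The first path is $J_*$-admissible. Its initial metric is $J_0$-admissible because $X_1=T\natural T_b$, and its final metric is $J_1$-admissible because $X_2=T_b\natural T$. By Proposition \ref{prop:compute}, it contributes $1$. Therefore
\[
 \chi(\varphi\,\#\,\id)=3\,\chi(\varphi_0\,\#\,\id)=1\in\Z/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $k\geq1$. Apply Theorem \ref{thm:precise} with $M=\#_k\,S^2\times S^2$.
\end{proof}

\subsection{Exotic disks}

\begin{proof}[Proof of Corollary \ref{cor:disks}]
Let $\Delta$ be the union of the cocores of the handles $K_{a_1},\dots,K_{a_n}$ of $W$. Its exterior is built from a $0$-handle and $2$-handles, so it is simply connected. By Lemma \ref{lem:top}, $\Delta$ and $\varphi(\Delta)$ are topologically isotopic.

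Suppose they are smoothly isotopic in $W\#M$, where $M=\#_k\,S^2\times S^2$. By isotopy extension, $\varphi\,\#\,\id$ is isotopic to a diffeomorphism $f$ preserving $\Delta$. Since $\Diff_\partial(D^2)$ is connected \cite{Smale} and $\pi_2(SO(2))=0$, a further isotopy makes $f$ the identity on $\Delta$ and on its tubular neighborhood $\bigcup_iK_{a_i}$. The straight path from $\mathsf g_1$ to $f^*\mathsf g_1$ then consists of empty metrics, by Lemma \ref{lem:empty}. So $\chi(\varphi\,\#\,\id)=0$, contradicting the computation above.
\end{proof}

\end{document}
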